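\documentclass[12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bc}{\mathbb{C}}
\newcommand{\bp}{\mathbb{P}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\cm}{\mathcal{M}}
\newcommand{\cn}{\mathcal{N}}
\newcommand{\cq}{\mathcal{Q}}
\newcommand{\cd}{\mathcal{D}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\CC}{\operatorname{CC}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ini}{\operatorname{in}}

\begin{document}

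\title[Positivity in equivariant elliptic cohomology]
{On Positivity in $T$-equivariant Elliptic Cohomology of Flag Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a positivity theorem for the product of two elliptic Schubert classes of $G/B$, where $G$ is any complex semisimple group. These classes depend on equivariant parameters, a parameter $h$, and a dynamical parameter. Suppose that all parameters are real, that the positive roots take values between $0$ and $h$, and that the dynamical parameters keep a distance of order $h$ from the affine root hyperplanes. Then every structure constant is a positive factor of controlled size times a square-free polynomial, with nonnegative integer coefficients, in the ratios $\theta(\beta)/\theta(h-\beta)$. Both inequalities on the parameters are needed already for $\bp^1$. The result is uniform in the rectangular period lattice, and the two bases of $K_T(G/B)$ studied by Graham and Kumar arise as limits.
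\end{abstract}

\maketitle

\section{Introduction}

Let $X=G/B$ be the flag variety of a complex semisimple group, $T\subset B$ a maximal torus, and $W$ the Weyl group. The positivity of classical Schubert calculus persists in richer cohomology theories, in a form which depends on the theory. Graham \cite{Gr} found this form for $H_T^*(X)$, and Brion \cite{Br} for $K(X)$. For $K_T(X)$ there are two natural bases. Griffeth and Ram \cite{GR} conjectured for one of them, and Graham and Kumar \cite{GK} for the other, that the structure constants lie in $\bz_+[e^{-\beta}-1]_{\beta\in\Delta^+}$ up to a predictable sign. Both conjectures were proved by Anderson, Griffeth and Miller \cite{AGM}. There are now extensions to Kac--Moody groups \cite{Ku,BK} and to quantum $K$-theory \cite{QK}.

Cohomology and $K$-theory correspond to the additive and the multiplicative group. The remaining one-dimensional groups are the elliptic curves. Schubert classes for the corresponding theory involve two further parameters, a number $h$ and a weight $\lambda$ called the dynamical parameter. They appear as the elliptic stable envelopes of Aganagic and Okounkov \cite{AO}. A construction from the elliptic genus of Borisov and Libgober \cite{BL} was given by Rim\'anyi and Weber \cite{RW}, and by Kumar, Rim\'anyi and Weber \cite{KRW} for $G/P$.

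Rim\'anyi \cite{Ri} raised the problem of finding a positivity property in this theory, pointing out that one must first decide what positivity means for an elliptic function. Results are known for degenerations of the elliptic classes. Knutson and Zinn-Justin \cite{KZJ} gave puzzle rules for motivic Segre classes on partial flag varieties with few steps. Sch\"urmann, Simpson and Wang \cite{SSW} proved that the Euler characteristic of a general triple intersection of Schubert cells has the expected sign. We know of no earlier positivity theorem for the elliptic structure constants of a general $G$.

The purpose of this paper is to prove one. For $\delta>0$ put $q=e^{-\delta}$ and
\begin{equation}\label{e.theta}
\theta(y)=(e^{y/2}-e^{-y/2})\prod_{k\ge1}\frac{(1-q^ke^y)(1-q^ke^{-y})}{(1-q^k)^2}.
\end{equation}
This is the odd theta function of the lattice $\delta\bz+2\pi i\bz$. It is positive on $(0,\delta)$. The elliptic class $E^u(\lambda)$ of the opposite Schubert variety $X^u$ is recalled in Section \ref{s.classes}. It depends on $\lambda$, on $h$, and on the equivariant parameter $a\in\operatorname{Lie}T$. We let the dynamical parameters add under multiplication, which makes the coefficients quasi-periodic (Lemma \ref{l.period}), and write
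\begin{equation}\label{e.constants}
E^u(\lambda)\,E^v(\mu)=\sum_{w\in W}c_{u,v}^w(\lambda,\mu)\,E^w(\lambda+\mu).
\end{equation}
For a real weight $\lambda$, set
\[
\|\lambda\|_\delta=\min_{\gamma\in\Delta^+}
\operatorname{dist}\bigl(\langle\lambda,\gamma^\vee\rangle,\,\delta\bz\bigr).
\]

\begin{theorem}\label{t.main}
There are a constant $C>0$ and polynomials
\[
P_{u,v}^w\in\bz_+[y_\beta]_{\beta\in\Delta^+}\qquad(u,v,w\in W),
\]
of degree at most one in each variable and all depending only on $G$, with the following properties.
\begin{enumerate}
\item[(a)] $P_{u,v}^w\ne0$ if and only if $u\le w$ and $v\le w$. If $u\le u'$, $v\le v'$ and $w'\le w$, then $P_{u,v}^w-P_{u',v'}^{w'}$ has nonnegative coefficients.
\item[(b)] Let $\delta>0$ be arbitrary, let $a,h,\lambda,\mu$ be real, and let $d$ be the least of $\|\lambda\|_\delta$, $\|\mu\|_\delta$, $\|\lambda+\mu\|_\delta$. Assume that
\begin{equation}\label{e.chamber}
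0<\beta(a)<h\quad\text{for all }\beta\in\Delta^+
\end{equation}
and that $d\ge Ch$. Then
\[
c_{u,v}^w(\lambda,\mu)=e^{L+R}\;
P_{u,v}^w\!\left(\frac{\theta(\beta(a))}{\theta(h-\beta(a))}\right),
\]
where $L=(w\lambda-u\lambda+w\mu-v\mu)(a)/\delta$, and $R$ is a real number with $|R|\le C(h+h/d)$.
\end{enumerate}
In particular, under the hypotheses of {\rm(b)}, $c_{u,v}^w(\lambda,\mu)>0$ if $u,v\le w$, and $c_{u,v}^w(\lambda,\mu)=0$ otherwise.
\end{theorem}

Thus $\theta(\beta)/\theta(h-\beta)$ plays the role that $\beta$ plays in cohomology and $e^{\beta}-1$ plays in $K$-theory. The usual sign $(-1)^{\ell(u)+\ell(v)+\ell(w)}$ is absorbed in our normalization of the classes. Neither $q$ nor $h$ is assumed small, and $\lambda/\delta$ and $\mu/\delta$ may lie in any alcoves. Example \ref{x.p1} shows that neither \eqref{e.chamber} nor the lower bound on $d$ can be dropped. The two bases considered in \cite{GK} are limits taken in two opposite alcoves (Remark \ref{r.limit}).

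The theorem concerns values at real points, and says nothing about individual coefficients of the $q$-expansion. We do not determine the best $C$, and we do not treat $G/P$ for $P\ne B$ (see Remark \ref{r.open}).

The proof compares $c_{u,v}^w$ with a trigonometric structure constant $b_{u,v}^w$, which depends only on the alcoves of the three dynamical parameters. A bound on $|c_{u,v}^w-b_{u,v}^w|$ alone would not suffice, since $b_{u,v}^w$ can vanish to high order on the boundary of the region \eqref{e.chamber}. We express $b_{u,v}^w$ through the Hilbert series of a sheaf on the cotangent bundle of a maximal unipotent subgroup of $G$. The inequalities \eqref{e.chamber} are what make this series converge. We then show that the support cycles of these sheaves are monotone in the Bruhat order. As a result, every elliptic correction term is dominated by the main term.

Several ingredients come from earlier work. The use of a unipotent group to obtain equivariant positivity goes back to \cite{Gr}. The application of Artin vanishing to intersections of cells is from \cite{SSW}. Characteristic cycles of Verma modules were used to prove positivity of characteristic classes in \cite{AMSS}. We use Saito's strictness theorem in the manner of Popa and Schnell \cite{PS}.

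The paper is organized as follows. Section \ref{s.classes} defines the elliptic and trigonometric classes and treats $\bp^1$. Section \ref{s.prelim} contains preliminary results on fiber products and Hodge modules. In Section \ref{s.poly} we construct the polynomials $P_{u,v}^w$ and prove Theorem \ref{t.main}(a). Section \ref{s.trig} proves positivity for the trigonometric classes. Section \ref{s.relation} compares the two bases and proves Theorem \ref{t.main}(b). Section \ref{s.special} discusses specializations.

\subsection{Definitions and notation}
All varieties are over $\bc$, and $G$ is connected and simply connected. Let $B^-$ be the opposite Borel subgroup, and let $U$ and $U^-$ be the unipotent radicals of $B$ and $B^-$. The roots of $U$ form the set $\Delta^+$, and $N=|\Delta^+|$. We write $\alpha_i$ and $s_i$ for the simple roots and reflections, $w_o$ for the longest element of $W$, and $\rho$ and $\rho^\vee$ for the half sums of the positive roots and coroots. Put
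\[
C_w=BwB/B,\qquad C^w=B^-wB/B,
\]
with closures $X_w$ and $X^w$. An element of $\ft=\operatorname{Lie}T$ or of $\ft^*$ is {\it real} if it lies in the real span of the coroots or of the roots. A real $\sigma\in\ft^*$ is {\it generic} if $\langle\sigma,\gamma^\vee\rangle\notin\bz$ for every root $\gamma$.

Put $\sh(y)=e^{y/2}-e^{-y/2}$. In the argument of $\theta$, $\sh$ or an exponential, a character $\tau$ of $T$ stands for the number $\tau(a)$. Constants implied by the symbol $O(\cdot)$ depend only on $G$.

The {\it Euler function} of a constructible complex assigns to each point the Euler characteristic of the stalk. A constructible function $\varphi$ on a smooth variety $V$ has a characteristic cycle $\CC(\varphi)$. This is an integral combination of conormal varieties in $T^*V$, additive in $\varphi$. We normalize it so that, when $\varphi$ is the Euler function of a perverse sheaf, it is the characteristic cycle of the corresponding regular holonomic $\cd$-module. In that case it is effective. See \cite[Chapter IX]{KS} and \cite{HTT}.

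\section{Elliptic Schubert classes}\label{s.classes}

\subsection{Bott--Samelson varieties}
Let $x_0\in\{e,w_o\}$ and let $(i_1,\dots,i_m)$ be a reduced word. Let $Z$ be the variety of sequences $(y_0,\dots,y_m)$ in $X$ such that $y_0=x_0B$ and, for each $j$, the points $y_{j-1}$ and $y_j$ have the same image modulo the minimal parabolic subgroup $P_{i_j}$. It is smooth and projective. The divisors $D_j=\{y_{j-1}=y_j\}$ form a simple normal crossing divisor $D$. Let $f:Z\to X$ send a sequence to $y_m$.

If $x_0=e$ and the word represents $w$, we write $Z=Z_w$. If $x_0=w_o$ and the word represents $w_ou$, we write $Z=Z^u$. One word is fixed for each element. The pair $(Z_w,D)$ carries an action of $B$, and $f$ restricts to an isomorphism from $Z_w\setminus D=f^{-1}(C_w)$ to $C_w$. The same holds for $Z^u$, with $B^-$ and $C^u$.

A $T$-fixed point $p$ of $Z$ is a sequence $(x_0,\dots,x_m)$ in $W$ with $x_j\in\{x_{j-1},x_{j-1}s_{i_j}\}$. Its tangent weights are the roots $\tau_j=-x_j\alpha_{i_j}$. It lies on $D_j$ exactly when $x_j=x_{j-1}$, and then $\tau_j$ is the weight normal to $D_j$. Put
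\[
\gamma_j=s_{i_m}\cdots s_{i_{j+1}}\alpha_{i_j}\in\Delta^+ .
\]
For every weight $\omega$ we have
\begin{equation}\label{e.telescope}
\sum_{j:\,p\in D_j}\langle\omega,\gamma_j^\vee\rangle\,\tau_j
=x_0s_{i_1}\cdots s_{i_m}\omega-x_m\omega .
\end{equation}
Indeed, let $\omega_j=x_js_{i_{j+1}}\cdots s_{i_m}\omega$. Then $\omega_{j-1}-\omega_j$ equals $\langle\omega,\gamma_j^\vee\rangle\tau_j$ if $p\in D_j$, and $0$ otherwise. A line bundle on $Z$ is determined by its weights at the fixed points. So, for integral $\omega$ and $\cl(\omega)=G\times^B\bc_{-\omega}$, we obtain the familiar non-equivariant isomorphism
\begin{equation}\label{e.chevalley}
f^*\cl(\omega)\simeq\co_Z\Bigl(\sum_j\langle\omega,\gamma_j^\vee\rangle D_j\Bigr).
\end{equation}

\subsection{The elliptic classes}
We identify an equivariant class on $X$ with its restriction to the fixed points. Thus classes are functions on $W$, multiplied pointwise. On $Z^u$ put $z_j=\langle\lambda+h\rho,\gamma_j^\vee\rangle$, and define
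\begin{multline}\label{e.elliptic}
E^u(\lambda)(x)=\prod_{\alpha\in\Delta^+}\frac{\theta(-x\alpha)}{\theta(h+x\alpha)}\\
\times\sum_{\substack{p\in(Z^u)^T\\ f(p)=x}}\
\prod_{j:\,p\notin D_j}\frac{\theta(h-\tau_j)}{\theta(\tau_j)}
\prod_{j:\,p\in D_j}\frac{\theta(h)\,\theta(z_j-\tau_j)}{\theta(\tau_j)\,\theta(z_j)} .
\end{multline}
This is the elliptic class of $X^u$ constructed in \cite{RW}, divided by the elliptic class of $X$. Our conventions differ from those of \cite{RW} in the sign of $h$, by a power of $\theta(h)$, and by an affine change of the dynamical parameter. The class does not depend on the reduced word \cite{RW}, although we shall not need this.

The function $E^u(\lambda)$ is supported on $\{x\ge u\}$, and its value at $u$ is a nonzero product. Hence these functions form a basis, and \eqref{e.constants} defines meromorphic functions $c_{u,v}^w$ of the parameters.

\subsection{The trigonometric classes}
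Let $\sigma$ be generic, and put $n_j=\lfloor\langle\sigma,\gamma_j^\vee\rangle\rfloor$. For a fixed point $p$ of $Z^u$ or $Z_w$, and for $x\in W$, set
\begin{gather*}
k_\sigma(p)=\prod_{j:\,p\notin D_j}\frac{\sh(h-\tau_j)}{\sh(\tau_j)}
\prod_{j:\,p\in D_j}\frac{\sh(h)\,e^{-(n_j+1/2)\tau_j}}{\sh(\tau_j)},\\
k_X(x)=\prod_{\alpha\in\Delta^+}\frac{\sh(h+x\alpha)}{\sh(-x\alpha)} .
\end{gather*}
Define
\[
K^u(\sigma)(x)=\frac1{k_X(x)}\sum_{\substack{p\in(Z^u)^T\\ f(p)=x}}k_\sigma(p),
\qquad
K_w(\sigma)(x)=\sum_{\substack{p\in(Z_w)^T\\ f(p)=x}}k_\sigma(p).
\]
Up to normalization, these are the twisted motivic Chern classes of Koncki and Weber \cite{KW}. If $\sigma$, $\sigma'$ and $\sigma+\sigma'$ are generic, write
\begin{equation}\label{e.b}
K^u(\sigma)\,K^v(\sigma')=\sum_{w\in W}b_{u,v}^w(\sigma,\sigma')\,K^w(\sigma+\sigma').
\end{equation}

To relate the two kinds of classes, put
\[
\Gamma(y)=\frac{\theta(y)}{\sh(y)},\qquad
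\Pi(y)=\prod_{k\ge0}(1-q^ke^{-y})(1-q^{k+1}e^y).
\]
Then $\theta(y)$ is a constant multiple of $e^{y/2}\Pi(y)$, and $\Pi(y+\delta)=-e^y\Pi(y)$. Therefore, for every integer $n$,
\begin{equation}\label{e.ratio}
\frac{\theta(z-y)}{\theta(z)}=e^{-(n+1/2)y}\,\frac{\Pi(z-n\delta-y)}{\Pi(z-n\delta)} .
\end{equation}
In particular, $E^u(\delta\sigma)\to K^u(\sigma)$ as $\delta\to\infty$.

\begin{lemma}\label{l.period}
For every integral weight $\omega$,
\[
c_{u,v}^w(\lambda+\delta\omega,\mu)=e^{w\omega-u\omega}\,c_{u,v}^w(\lambda,\mu).
\]
The same holds for translation of $\mu$, with $v$ in place of $u$.
\end{lemma}

\begin{proof}
By \eqref{e.ratio} and \eqref{e.telescope}, we have $E^u(\lambda+\delta\omega)(x)=e^{x\omega-u\omega}E^u(\lambda)(x)$. Apply this on both sides of \eqref{e.constants}.
\end{proof}

\begin{example}\label{x.p1}
Let $G=SL_2$, with $W=\{e,s\}$ and positive root $\alpha$. Identify $\lambda$ with $\langle\lambda,\alpha^\vee\rangle$. The values of the classes at $(e,s)$ are
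\[
E^e(\lambda)=\Bigl(1,\ \frac{\theta(h)\,\theta(\lambda+h-\alpha)}{\theta(\lambda+h)\,\theta(h-\alpha)}\Bigr),
\qquad
E^s(\lambda)=\Bigl(0,\ \frac{\theta(\alpha)}{\theta(h-\alpha)}\Bigr).
\]
Thus $c_{e,e}^e=1$, $c_{e,s}^s=E^e(\lambda)(s)$ and $c_{s,s}^s=\theta(\alpha)/\theta(h-\alpha)$. The three-term identity of Weierstrass gives
\[
c_{e,e}^s=\frac{\theta(h)}{\theta(h-\alpha)}\cdot
\frac{\theta(\lambda)\,\theta(\mu)\,\theta(\lambda+\mu+2h-\alpha)}
{\theta(\lambda+h)\,\theta(\mu+h)\,\theta(\lambda+\mu+h)} .
\]
The constant $c_{s,s}^s$ changes sign at $\alpha=0$ and at $\alpha=h$. The constant $c_{e,e}^s$ is negative if \eqref{e.chamber} holds, $-h<\lambda<0$ and $\|\mu\|_\delta>3h$. So both hypotheses of Theorem \ref{t.main}(b) are needed. The polynomials constructed below are $P_{e,e}^e=1$, $P_{s,s}^s=y_\alpha$ and $P_{e,s}^s=P_{s,e}^s=P_{e,e}^s=1+y_\alpha$.
\end{example}

\section{Preliminary results on fiber products and Hodge modules}\label{s.prelim}

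A {\it marked variety} is a smooth equidimensional $T$-variety $Y$ with compact fixed locus, together with a $T$-stable simple normal crossing divisor $D=\sum D_j$ and numbers $\sigma_j\in\br\setminus\bz$. We allow $Y$ and the smooth divisors $D_j$ to be empty or disconnected. Put $Y^\circ=Y\setminus D$. By the {\it strata} of $Y$ we mean $Y$ and all intersections of the $D_j$.

Let $t_i$ and $l_i$ be the equivariant Chern roots of $T_Y$ and $T_Y(-\log D)$. Define
\[
\kappa(Y)=\prod_i\sh(h-l_i)\,\prod_i\frac{t_i}{\sh(t_i)}\,
\exp\Bigl(-\sum_j\bigl(\lfloor\sigma_j\rfloor+\tfrac12\bigr)[D_j]\Bigr).
\]
This is a power series in $h$ with coefficients in completed equivariant cohomology. Integrals over $Y$ are defined by the localization formula. If $Y$ is compact, they are power series in $(a,h)$.

A generic weight $\sigma$ marks a Bott--Samelson variety $Z$ by the numbers $\sigma_j=\langle\sigma,\gamma_j^\vee\rangle$. At a fixed point $p$, the weights of $T_Z(-\log D)$ are $\tau_j$ for $p\notin D_j$ and $0$ for $p\in D_j$. So the contribution of $p$ to $\int_Z\kappa(Z)$ is $k_\sigma(p)$.

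\subsection{Fiber products}
Let $\sigma$, $\sigma'$ and $\sigma+\sigma'$ be generic. Define
\begin{align*}
Y_u^w&=Z^u\times_XZ_w,\\
Y_{u,v}^w&=\{(g,y,y',y'')\in U\times Z^u\times Z^v\times Z_w:\ f(y)=gf(y')=f(y'')\},
\end{align*}
where $T$ acts on $U$ by conjugation. Pull back the boundary divisors from the factors. Mark them by $(\sigma,-\sigma)$ in the first case and by $(\sigma,\sigma',-\sigma-\sigma')$ in the second. The projection $\pi:Y_{u,v}^w\to U$ is projective.

\begin{lemma}\label{l.fiber}
\begin{enumerate}
\item[(a)] $Y_u^w$ and $Y_{u,v}^w$ are marked varieties, of dimensions $\ell(w)-\ell(u)$ and $N+\ell(w)-\ell(u)-\ell(v)$. In both cases $Y^\circ$ is affine.
\item[(b)] If $\sigma$ and $\sigma'$ are rational, then in both cases a positive multiple of $\sum\sigma_jD_j$ is a principal divisor.
\item[(c)] For any class $\Psi$ in the completed equivariant cohomology of $Z^u$,
\[
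\int_{Y_u^w}\Psi\,\kappa(Y_u^w)=
\sum_{p\in(Z^u)^T}\Psi(p)\,\frac{k_\sigma(p)}{k_X(f(p))}\,K_w(-\sigma)(f(p)).
\]
\item[(d)] We have
\begin{multline*}
\int_{Y_{u,v}^w}\kappa(Y_{u,v}^w)=\prod_{\beta\in\Delta^+}\frac{\sh(h-\beta)}{\sh(\beta)}\\
\times\sum_{x\in W}K^u(\sigma)(x)\,K^v(\sigma')(x)\,K_w(-\sigma-\sigma')(x).
\end{multline*}
\end{enumerate}
\end{lemma}

\begin{proof}
The strata of $Z^u$ are $B^-$-stable and those of $Z_w$ are $B$-stable. Since $\mathfrak b^-+\mathfrak b=\mathfrak g$, their maps to $X$ are transverse. For $g\in U$ we have $\mathfrak u+\operatorname{Ad}(g)\mathfrak b^-=\mathfrak g$. Hence the map $U\times Z^v\to X$, $(g,y')\mapsto gf(y')$, is smooth on every stratum. This proves the first sentence of (a). The open parts $Y^\circ$ are closed in the affine varieties $C^u\times C_w$ and $U\times C^u\times C^v\times C_w$, which proves the second.

The line bundles $\cl(\omega)$ are $G$-equivariant, so their pullbacks through the different factors are isomorphic. The marking weights add up to zero, and (b) follows from \eqref{e.chevalley}.

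In each case $Y$ is the inverse image of the small diagonal under a map from the ambient product $Y'$ to $X^2$ or $X^3$. By transversality on all strata, the normal bundle of $Y$ in $Y'$ is the quotient both of the tangent bundles and of the logarithmic tangent bundles. It is the pullback of $T_X$ or of $T_X^{\oplus2}$. Therefore
\[
\kappa(Y)=\kappa(Y')|_Y\cdot\prod_t\frac{\sh(t)}{t\,\sh(h-t)},
\]
where $t$ runs over the Chern roots of the normal bundle. At a fixed point of $Y'$, the class $[Y]$ restricts to $\prod t$ if the point lies on $Y$, and to $0$ otherwise. Localization on $Y'$ now gives (c) and (d).
\end{proof}

\subsection{Hilbert series}
Let $V$ be either $0$ or the $T$-module $\mathfrak u$, which we identify with $U$ by the exponential map. The ring
\[
S=\bc[T^*V]=\Sym(V^*)\otimes\Sym(V)
\]
is graded by the weights of $T$ and by the degree in the second factor. For a finitely generated graded $S$-module $M$, put
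\[
H(M)=\sum_{\tau,k}\dim M_{\tau,k}\;e^{\tau-kh}.
\]
The generators of $S$ contribute the monomials $e^{-\beta}$ and $e^{\beta-h}$, where $\beta$ is a weight of $V$. So this series of nonnegative terms converges in the region \eqref{e.chamber}.

\begin{proposition}\label{p.hodge}
Let $Y$ be a marked variety of dimension $n$, and let $\pi:Y\to V$ be projective and $T$-equivariant. Assume that $Y^\circ$ is affine, that the $\sigma_j$ are rational, and that a positive multiple of $\sum\sigma_jD_j$ is principal. Put
\[
\varphi(g)=(-1)^n\chi\bigl(Y^\circ\cap\pi^{-1}(g)\bigr),\qquad g\in V.
\]
Then there is a finitely generated graded $S$-module $M$ such that
\[
\int_Y\kappa(Y)=e^{nh/2}\,H(M)\prod_{\beta}(1-e^{\beta-h}),
\]
the product being over the weights of $V$. The support of $M$ is empty or of pure dimension $\dim V$, and its support cycle is $\CC(\varphi)$. The module $M$ depends on the $\sigma_j$ only through their integer parts.
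\end{proposition}

\begin{proof}
Put $\cn=\omega_Y(-\sum\lfloor\sigma_j\rfloor D_j)$. Since $\sum l_i=\sum t_i-[D]$, we have
\[
\kappa(Y)=e^{nh/2}\operatorname{ch}(\cn)\,\prod_i(1-e^{l_i-h})\,\operatorname{td}(Y).
\]
The equivariant Lefschetz--Riemann--Roch formula then gives
\begin{equation}\label{e.rr}
\int_Y\kappa(Y)=e^{nh/2}\sum_k(-e^{-h})^k\,
\chi_T\bigl(Y,\cn\otimes\textstyle\bigwedge^kT_Y(-\log D)\bigr).
\end{equation}
Here the cohomology groups are finitely generated $\bc[V]$-modules, and $\chi_T$ is the alternating sum of their characters.

The differential $d\pi:T_Y(-\log D)\to V\otimes\co_Y$ defines a $T$-equivariant graded Koszul complex $\mathcal K$, with
\[
\mathcal K^{-k}=\cn\otimes\textstyle\bigwedge^kT_Y(-\log D)\otimes\Sym(V).
\]
The factor $\bigwedge^k$ is placed in degree $k$ for the grading. Let $M=\mathbb H^0(Y,\mathcal K)$. By \eqref{e.rr}, it suffices to show that the other hypercohomology groups vanish and that $M$ has the asserted support. Neither statement involves the action of $T$.

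Choose a rational function $F$ with divisor $m\sum\sigma_jD_j$, where $m>0$. The connection $d-dF/(mF)$ on $\co_{Y^\circ}$ defines a rank one local system $\mathbb L$ of finite order. On the lattice $\co_Y(-\sum\lfloor\sigma_j\rfloor D_j)$ its residues are $r_j=\lfloor\sigma_j\rfloor-\sigma_j\in(-1,0)$. In particular the monodromy around each $D_j$ is nontrivial. Hence, for the inclusion $\iota:Y^\circ\to Y$,
\[
\iota_!\mathbb L[n]=R\iota_*\mathbb L[n].
\]
The morphism $\pi\iota$ is affine. By Artin's theorem \cite[\S4.1]{BBD}, the complex
\[
R(\pi\iota)_!\mathbb L[n]=R(\pi\iota)_*\mathbb L[n]
\]
is therefore perverse. Its Euler function is $\varphi$.

Let $\cm$ be the right $\cd_Y$-module corresponding to $\iota_!\mathbb L[n]$, with the filtration $F_k\cm=\cn\cdot F_k\cd_Y$. The sum of the Galois conjugates of $\mathbb L$ underlies a polarizable rational variation of Hodge structure of type $(0,0)$. We use two theorems of Saito.
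\begin{enumerate}
\item[(i)] The intermediate extension of such a variation across a normal crossing divisor is a polarizable Hodge module. Up to a shift, its Hodge filtration is generated over $\cd_Y$ by the Deligne lattice with residues in $(-1,0]$ \cite[\S3]{Sa2}.
\item[(ii)] The filtered direct image of a polarizable Hodge module under a projective morphism is strict \cite[Th\'eor\`eme 5.3.1]{Sa1}.
\end{enumerate}
By (i), $(\cm,F)$ is, up to a shift, a direct summand of the filtered $\cd$-module underlying a polarizable Hodge module. By (ii), $\pi_+(\cm,F)$ is strict.

Take local coordinates $\zeta_1,\dots,\zeta_n$ in which $D=\{\zeta_1\cdots\zeta_k=0\}$. The left module corresponding to $\cm$ is generated by a generator of the lattice, subject to the relations $\zeta_j\partial_j=r_j$ for $j\le k$ and $\partial_j=0$ for $j>k$. The symbols of these relations form a regular sequence and a local basis of $T_Y(-\log D)$. Thus $\gr^F\cm$ has the Koszul resolution
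\[
\cn\otimes\textstyle\bigwedge^\bullet T_Y(-\log D)\otimes\Sym(T_Y).
\]
Laumon's formula for the associated graded of a direct image (\cite{La}; see also \cite{PS}) now reads
\[
\gr^F\pi_+\cm\simeq
R\pi_*\bigl(\gr^F\cm\otimes^L_{\Sym(T_Y)}\pi^*\Sym(T_V)\bigr)\simeq R\pi_*\mathcal K .
\]
By strictness, $\mathbb H^i(Y,\mathcal K)$ is the module of sections of $\gr^F\mathcal H^i\pi_+\cm$. By the perversity proved above, it is zero for $i\ne0$. For $i=0$ it is the associated graded of a good filtration on a holonomic module with characteristic cycle $\CC(\varphi)$. This proves the proposition.
\end{proof}

\section{The polynomials $P_{u,v}^w$}\label{s.poly}

Define a constructible function on $U$ and a cycle in $T^*U$ by
\[
\varphi_{u,v}^w(g)=(-1)^{N+\ell(w)-\ell(u)-\ell(v)}\,\chi(C^u\cap gC^v\cap C_w),
\qquad \Lambda_{u,v}^w=\CC(\varphi_{u,v}^w).
\]
This is the function $\varphi$ attached to $\pi:Y_{u,v}^w\to U$. By Lemma \ref{l.fiber} and Proposition \ref{p.hodge}, the cycle $\Lambda_{u,v}^w$ is effective. It does not depend on the marking.

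\subsection{Monotonicity}

\begin{proposition}\label{p.monotone}
If $u\le u'$, $v\le v'$ and $w'\le w$, then $\Lambda_{u,v}^w-\Lambda_{u',v'}^{w'}$ is effective.
\end{proposition}

\begin{proof}
We may assume that only one of the three indices changes. Let $O$ and $O'\subset\overline O$ be the cells corresponding to its old and new values. They are orbits of a group $U'$, equal to $U$ or $U^-$.

Under the localization equivalence and the Riemann--Hilbert correspondence, the sheaves $\bc_O[\dim O]$, extended by zero, correspond to the Verma modules of the principal block \cite[Chapter 12]{HTT}. By the embedding theorem for Verma modules \cite{BGG}, there is an injection of perverse sheaves
\[
\bc_{O'}[\dim O']\hookrightarrow\bc_O[\dim O].
\]
Its cokernel $\cq$ is a $U'$-equivariant perverse sheaf on $X$, with Euler function
\[
(-1)^{\dim O}1_O-(-1)^{\dim O'}1_{O'} .
\]

Define $A$ in the same way as $Y_{u,v}^w$, but omit the Bott--Samelson factor of the index which changes. As in Lemma \ref{l.fiber}, $A$ is smooth and projective over $U$, its boundary has simple normal crossings, and $A^\circ$ is affine. Mark the two remaining factors by $\sigma$ and $-\sigma$, with $\sigma$ generic and rational. As in the proof of Proposition \ref{p.hodge}, this gives a rank one local system $\mathbb L$ on $A^\circ$ with nontrivial monodromy around every boundary component.

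A point of $A$ determines $g\in U$ and a common point $x\in X$. Let $\psi:A\to X$ be given by $x$ if the changing index is $u$ or $w$, and by $g^{-1}x$ if it is $v$. The map
\[
\widetilde\psi:U'\times A\to X,\qquad (g',y)\mapsto g'\psi(y),
\]
is smooth on every stratum. Indeed, on each stratum the image of $d\psi$ contains the tangent space to the orbit of the unipotent group opposite to $U'$. For the index $v$ this is seen by varying $g$. For the other two indices it follows from the smoothness of $U\times Z^v\to X$ on strata.

Put $\mathcal F=\psi^*\cq|_{A^\circ}\otimes\mathbb L\,[\dim A-N]$. By equivariance, the pullback of $\psi^*\cq$ to $U'\times A$ is $\widetilde\psi^*\cq$. Locally in the analytic topology, $\widetilde\psi$ is a projection $X\times A_0\to X$, with the boundary and the local system coming from $A_0$. It follows that $\mathcal F$ is perverse and, by the K\"unneth formula, that its $!$-extension and its $*$-extension to $A$ agree.

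Since $A\to U$ is proper, the two direct images of $\mathcal F$ under the affine morphism $A^\circ\to U$ agree. By Artin's theorem they are perverse. Their Euler function is obtained by integrating that of $\mathcal F$ along the fibers, so it equals $\varphi_{u,v}^w-\varphi_{u',v'}^{w'}$. The characteristic cycle of this function is therefore effective.
\end{proof}

\subsection{Degeneration to coordinate subspaces}\label{ss.degenerate}
Let $x_\beta$ ($\beta\in\Delta^+$) be the root coordinates on $U=\mathfrak u$, and let $\xi_\beta$ be the dual coordinates on the fibers of $T^*U$. For each $\beta$, let $\bc^*$ act by scaling $x_\beta$ by $t$ and $\xi_\beta$ by $t^{-1}$. These actions commute with each other and preserve the grading of $S$.

Fix an order on $\Delta^+$. Given an $N$-dimensional cycle $\Lambda$, take its limit as $t\to0$ under each of these actions in turn, and call the result $\ini(\Lambda)$. The operation $\ini$ is additive and preserves effectivity.

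Each action is induced by automorphisms of $U$, and a limit of conormal varieties is a sum of conormal varieties \cite{FKM}. Moreover $\ini(\Lambda)$ is invariant under all $N$ actions. So the components of $\ini(\Lambda_{u,v}^w)$ are conormal to coordinate subspaces. That is, they are among the spaces
\[
L_I=\{x_\beta=0\ \text{for }\beta\in I,\quad \xi_\beta=0\ \text{for }\beta\notin I\},
\qquad I\subset\Delta^+ .
\]
Write $\ini(\Lambda_{u,v}^w)=\sum_In_I[L_I]$, with $n_I\in\bz_+$, and define
\begin{equation}\label{e.P}
P_{u,v}^w=\sum_{I\subset\Delta^+}n_I\prod_{\beta\in I}y_\beta .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t.main}{\rm(a)}]
The second assertion follows from Proposition \ref{p.monotone}.

If $P_{u,v}^w\ne0$, then $C^u\cap gC^v\cap C_w$ is nonempty for some $g\in U$. Since $C_w$ is $U$-stable, it meets both $C^u$ and $C^v$. Hence $u,v\le w$.

Conversely, suppose that $u,v\le w$. Since $C^w\cap C_w$ is a point, we have $\varphi_{w,w}^w(1)=\pm1$. A nonzero function has a nonzero characteristic cycle. The limit of this effective cycle is nonzero as well, because its components are $T$-stable cones and so pass through the origin. Thus $P_{w,w}^w\ne0$, and monotonicity gives $P_{u,v}^w\ne0$.
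\end{proof}

\section{Positivity for the trigonometric classes}\label{s.trig}

\begin{lemma}\label{l.dual}
For generic $\sigma$, the sum $\sum_{x\in W}K^u(\sigma)(x)\,K_w(-\sigma)(x)$ equals $1$ if $u=w$, and $0$ otherwise.
\end{lemma}

\begin{proof}
The classes depend only on the alcove of $\sigma$, so we may take $\sigma$ rational. By Lemma \ref{l.fiber}(c), the sum is $\int\kappa(Y_u^w)$. If $u=w$, then $Y_u^w$ is a point. If $u\ne w$, then $C^u\cap C_w$ has no $T$-fixed point, so its Euler characteristic is zero. Proposition \ref{p.hodge}, with $V=0$, then gives $M=0$.
\end{proof}

Fix a bounded fundamental domain $\Sigma$ for the weight lattice in the space of real weights.

\begin{proposition}\label{p.trig}
Let $\sigma,\sigma'\in\Sigma$, with $\sigma$, $\sigma'$ and $\sigma+\sigma'$ generic. Throughout the region \eqref{e.chamber},
\[
b_{u,v}^w(\sigma,\sigma')=e^{O(h)}\,P_{u,v}^w\!\left(\frac{\sh(\beta)}{\sh(h-\beta)}\right),
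\]
with a real exponent. Consequently, if $u\le u'$, $v\le v'$ and $w'\le w$, then
\begin{equation}\label{e.dominate}
0\le b_{u',v'}^{w'}(\sigma,\sigma')\le e^{O(h)}\,b_{u,v}^w(\sigma,\sigma').
\end{equation}
\end{proposition}

\begin{proof}
We may take $\sigma$ and $\sigma'$ rational without changing the three alcoves. By Lemma \ref{l.dual}, $b_{u,v}^w$ is the sum over $x$ in Lemma \ref{l.fiber}(d). Proposition \ref{p.hodge} therefore gives
\begin{equation}\label{e.hilbert}
b_{u,v}^w(\sigma,\sigma')=e^{2\rho+(\ell(w)-\ell(u)-\ell(v))h/2}\,H(M)\prod_{\beta\in\Delta^+}(1-e^{-\beta}),
\end{equation}
where $M$ has support cycle $\Lambda_{u,v}^w$. Since $\Sigma$ is bounded, only finitely many modules $M$ occur. Note also that, in the region \eqref{e.chamber}, any fixed linear form in $(a,h)$ is $O(h)$.

Present $M$ as a quotient of a graded free module. Take the limit of the submodule of relations under the actions of Section \ref{ss.degenerate}, one after another. This is a sequence of flat degenerations. It yields a graded module $M_0$ with $H(M_0)=H(M)$, whose support is the union of the $L_I$ with $n_I>0$, and whose multiplicity along $L_I$ is $n_I$.

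Choose a filtration of $M_0$ whose quotients are shifts of modules $S/\mathfrak p$, with $\mathfrak p$ a homogeneous prime. Each shift multiplies the Hilbert series by $e^{O(h)}$. The prime $\mathfrak p_I$ of $L_I$ occurs exactly $n_I$ times. Any other prime $\mathfrak p$ which occurs strictly contains some $\mathfrak p_I$ with $n_I>0$. Choose a homogeneous $F\in\mathfrak p\setminus\mathfrak p_I$. Its degree contributes a monomial $e^{-l}$ with $0<l=O(h)$, so
\[
0\le H(S/\mathfrak p)\le H\bigl(S/(\mathfrak p_I,F)\bigr)
=(1-e^{-l})\,H(S/\mathfrak p_I)\le O(h)\,H(S/\mathfrak p_I).
\]
Adding these contributions, we get $H(M)=e^{O(h)}\sum_In_IH(S/\mathfrak p_I)$. Finally,
\[
H(S/\mathfrak p_I)\prod_{\beta\in\Delta^+}(1-e^{-\beta})
=\prod_{\beta\in I}\frac{1-e^{-\beta}}{1-e^{\beta-h}}
=e^{O(h)}\prod_{\beta\in I}\frac{\sh(\beta)}{\sh(h-\beta)} .
\]
Together with \eqref{e.hilbert}, this proves the first assertion. The second follows from it and Theorem \ref{t.main}(a).
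\end{proof}

\section{The relation between the elliptic and trigonometric bases}\label{s.relation}

We begin with an estimate which is uniform in $\delta$. Put $\phi(y)=1/(e^y-1)$.

\begin{lemma}\label{l.theta}
Let $0<r\le\delta/2$ and $r\le z\le\delta-r$. On the complex disc $|y|\le r/2$, the functions $\Pi(z-y)/\Pi(z)$ and $\Gamma(y)$ have holomorphic logarithms of absolute value at most $3|y|\,\phi(r/2)$.
\end{lemma}

\begin{proof}
Both functions equal $1$ at $y=0$, so it suffices to bound their logarithmic derivatives. For $\operatorname{Re}y>0$ we have $\phi(y)=\sum_{n\ge1}e^{-ny}$. Hence $|\phi(y)|\le\phi(\operatorname{Re}y)$ and $|\phi'(y)|\le|\phi'(\operatorname{Re}y)|$. Both $\phi$ and $|\phi'|$ decrease on the positive real axis.

We have
\[
\frac{\Pi'}{\Pi}(x)=\sum_{k\ge0}\bigl(\phi(x+k\delta)-\phi(\delta-x+k\delta)\bigr).
\]
If $|x-z|\le r/2$, then $x$ and $\delta-x$ have real part at least $r/2$, and they are at distance at most $\delta$ from each other. The term $k=0$ is bounded by $2\phi(r/2)$. The sum of the other terms is bounded by
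\[
\sum_{k\ge1}\delta\,|\phi'(r/2+k\delta)|\le\int_{r/2}^\infty|\phi'|=\phi(r/2).
\]

Similarly, $\Gamma'(y)/\Gamma(y)=\sum_{k\ge1}\bigl(\phi(k\delta+y)-\phi(k\delta-y)\bigr)$. For $|y|\le r/2\le\delta/4$, this is bounded by
\[
\sum_{k\ge1}\frac\delta2\,|\phi'(k\delta-\delta/4)|\le\phi(\delta/4)\le\phi(r/2).\qedhere
\]
\end{proof}

\begin{proposition}\label{p.transition}
Let $\lambda$ be real, with $\sigma=\lambda/\delta$ in $\Sigma\cup(\Sigma+\Sigma)$. Assume \eqref{e.chamber}, and let $\|\lambda\|_\delta\ge d\ge16Nh$. Write
\[
E^u(\lambda)=\sum_{u'\in W}m_{u,u'}(\lambda)\,K^{u'}(\sigma).
\]
Then $m_{u,u'}(\lambda)=0$ unless $u\le u'$. Each entry of the matrix $m(\lambda)$ differs from the corresponding entry of the identity matrix by $O\bigl(h\,e^{O(h)}\phi(d/4)\bigr)$.
\end{proposition}

\begin{proof}
Since $0<\langle\rho,\gamma_j^\vee\rangle\le N$, the numbers $z_j-n_j\delta$ lie in $[d/2,\delta-d/2]$. Put
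\[
\Pi_j(y)=\frac{\Pi(z_j-n_j\delta-y)}{\Pi(z_j-n_j\delta)} .
\]
Let $t_i$, $l_i$ and $t_i'$ be the equivariant Chern roots of $T_{Z^u}$, $T_{Z^u}(-\log D)$ and $f^*T_X$. Consider the class
\[
\Psi=\prod_i\frac{\Gamma(h-l_i)}{\Gamma(t_i)}\,
\prod_i\frac{\Gamma(t_i')}{\Gamma(h-t_i')}\,\prod_j\Pi_j([D_j])
\]
on $Z^u$. By \eqref{e.ratio}, the contribution of $p$ to \eqref{e.elliptic} is $\Psi(p)k_\sigma(p)/k_X(x)$. Lemma \ref{l.dual} then gives
\begin{equation}\label{e.m}
m_{u,u'}=\sum_{\substack{p\in(Z^u)^T,\ p'\in(Z_{u'})^T\\ f(p)=f(p')}}
\Psi(p)\,\frac{k_\sigma(p)\,k_{-\sigma}(p')}{k_X(f(p))} .
\end{equation}
The sum is empty unless $u\le u'$. If $\Psi$ is replaced by $1$, it gives the identity matrix.

The individual terms of \eqref{e.m} are unbounded near the boundary of \eqref{e.chamber}. We first show that their poles cancel. Keep the numbers $z_j$ fixed, and regard \eqref{e.m} as a function of complex variables $(a,h)$ on the convex open set $\Omega$ defined by
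\[
|h|,\ |\beta(a)|<d/8,\qquad |\operatorname{Im}h|,\ |\operatorname{Im}\beta(a)|<1
\qquad(\beta\in\Delta^+).
\]
By Lemma \ref{l.theta} with $r=d/2$, each $\Psi(p)$ is holomorphic on $\Omega$. So \eqref{e.m} can have poles only along the hyperplanes $\beta(a)=0$ and $\beta(a)=\pm h$. By Lemma \ref{l.fiber}(c), its expansion at the origin is the integral of $\Psi\kappa$ over the compact variety $Y_u^{u'}$. This is a power series, so \eqref{e.m} is holomorphic at the origin. Each of the hyperplanes passes through the origin and meets $\Omega$ in a connected set. Hence \eqref{e.m} is holomorphic on all of $\Omega$.

Return to the given real point $(a,h)$, and put $\eta=\min(h,1)$. Consider the points $(a+\zeta\rho^\vee,h)$ with $\zeta\in\bc$ and $|\zeta|\le\eta/(2N)$. They lie in $\Omega$, because each $\beta(a)$ changes by at most $\eta/2$. There are at most $3N$ values of $\zeta$ at which one of the forms $\beta$, $h\pm\beta$ vanishes. So we can choose a circle $|\zeta|=r_0$ in this disc whose distance from all these values is at least $c\eta$, where $c>0$ depends only on $N$.

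On this circle, each factor $\sh$ in a denominator of \eqref{e.m} has an argument of modulus at least $c\eta$, with imaginary part at most $1/2$ in absolute value. Its reciprocal is therefore $O(1/\eta)$. Each factor $\sh$ in a numerator has argument $O(h)$, so it is $O(\eta\,e^{O(h)})$. The numerator and denominator of each term contain equally many such factors. The exponential factors have modulus $e^{O(h)}$, since $\sigma$ is bounded. Thus
\[
\frac{k_\sigma(p)\,k_{-\sigma}(p')}{k_X(f(p))}=O\bigl(e^{O(h)}\bigr)
\]
on the circle. Lemma \ref{l.theta} gives $\log\Psi(p)=O(h\,\phi(d/4))$ there. Since $h\,\phi(d/4)\le4h/d\le1$, we also have $\Psi(p)-1=O(h\,\phi(d/4))$.

The asserted estimate therefore holds on the circle. By the maximum principle, it holds at $\zeta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}{\rm(b)}]
By Lemma \ref{l.period}, translating $\lambda$ or $\mu$ by $\delta$ times an integral weight does not change $e^{-L}c_{u,v}^w$. It does not change $d$ either. So we may assume that $\sigma=\lambda/\delta$ and $\sigma'=\mu/\delta$ lie in $\Sigma$. Then $L=O(h)$.

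We have $\phi(d/4)\le8e^{-d/8}/d$. Hence, for any constant $C_1$,
\begin{equation}\label{e.small}
h\,e^{C_1h}\phi(d/4)\le8h/d\le8/C\qquad\text{whenever } C\ge8C_1 .
\end{equation}
Take $C$ large. Then Proposition \ref{p.transition} applies to $\lambda$, $\mu$ and $\lambda+\mu$. By \eqref{e.small}, the matrix $m(\lambda+\mu)$ is invertible. Its inverse $\overline m$ is triangular for the Bruhat order and satisfies an estimate of the same form. From \eqref{e.constants} and \eqref{e.b} we obtain
\begin{equation}\label{e.expand}
c_{u,v}^w(\lambda,\mu)=\sum_{u'\ge u,\ v'\ge v,\ w'\le w}
m_{u,u'}(\lambda)\,m_{v,v'}(\mu)\,b_{u',v'}^{w'}(\sigma,\sigma')\,\overline m_{w',w} .
\end{equation}
The triples $(u',v',w')$ in this sum are exactly those to which \eqref{e.dominate} applies. So there is a constant $C_1$, depending only on $G$, such that
\[
\bigl|c_{u,v}^w(\lambda,\mu)-b_{u,v}^w(\sigma,\sigma')\bigr|
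\le C_1\,h\,e^{C_1h}\phi(d/4)\;b_{u,v}^w(\sigma,\sigma').
\]
If $C\ge16C_1$, then by \eqref{e.small} the factor in front of $b_{u,v}^w$ is at most $8C_1h/d\le1/2$. All the quantities are real, so
\[
c_{u,v}^w(\lambda,\mu)=e^{O(h/d)}\,b_{u,v}^w(\sigma,\sigma').
\]
Finally, Lemma \ref{l.theta} gives
\[
\frac{\theta(\beta)}{\theta(h-\beta)}=e^{O(h/d)}\,\frac{\sh(\beta)}{\sh(h-\beta)} .
\]
Since $P_{u,v}^w$ has nonnegative coefficients and degree at most $N$, the theorem now follows from Proposition \ref{p.trig}, after increasing $C$ once more.
\end{proof}

\section{Specializations}\label{s.special}

Theorem \ref{t.main} is uniform as $a\to0$, so it has a non-equivariant consequence.

\begin{corollary}\label{c.noneq}
Let $h>0$, and let $\lambda,\mu$ be real with $d\ge Ch$. Then $c_{u,v}^w(\lambda,\mu)$ is holomorphic at $a=0$. For general $g\in U$,
\[
c_{u,v}^w(\lambda,\mu)\big|_{a=0}
=e^R\,(-1)^{\ell(w)-\ell(u)-\ell(v)}\chi(C^u\cap gC^v\cap C_w),
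\]
with $R$ real and $|R|\le C(h+h/d)$. This number is positive if $X^u\cap gX^v\cap X_w$ is nonempty, and zero otherwise.
\end{corollary}

\begin{proof}
By Lemma \ref{l.period} we may assume that $\lambda/\delta,\mu/\delta\in\Sigma$. The matrices $m$ are holomorphic at $a=0$ by the proof of Proposition \ref{p.transition}. By continuity they are close to the identity there. The functions $b_{u',v'}^{w'}$ are holomorphic at $a=0$ by \eqref{e.hilbert}. So the first assertion follows from \eqref{e.expand}.

Letting $a\to0$ in Theorem \ref{t.main} gives the value $e^RP_{u,v}^w(0)$. A conormal variety of a proper subvariety of $U$ has no limit component equal to the zero section. Therefore $P_{u,v}^w(0)$ is the multiplicity of the zero section in $\Lambda_{u,v}^w$. This multiplicity is $(-1)^N\varphi_{u,v}^w(g)$ for general $g$, which proves the formula.

If $X^u\cap gX^v\cap X_w$ is empty, the value is zero. Otherwise choose $u'\ge u$, $v'\ge v$ and $w'\le w$ such that $C^{u'}\cap gC^{v'}\cap C_{w'}$ is nonempty and $\ell(w')-\ell(u')-\ell(v')$ is minimal. This intersection equals $X^{u'}\cap gX^{v'}\cap X_{w'}$. It is both affine and projective, hence finite, and its Euler characteristic is nonzero. So $P_{u,v}^w(0)\ge P_{u',v'}^{w'}(0)>0$.
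\end{proof}

\begin{remark}\label{r.limit}
Put $\lambda=\delta\sigma$ and $\mu=\delta\sigma'$. Let first $\delta\to\infty$ and then $h\to\infty$. For fixed $a$ with all $\beta(a)>0$, this iterated limit can be taken inside the region of Theorem \ref{t.main}. By the computation leading to \eqref{e.rr}, the class $e^{\ell(u)h/2}K^u(\sigma)$ tends to
\[
f_*\Bigl[\omega_{Z^u}\bigl(-\textstyle\sum_jn_jD_j\bigr)\Bigr]\cdot[\omega_X]^{-1}\in K_T(X).
\]
If $\sigma$ is small and dominant, then all $n_j=0$, and the limit is $(-1)^{\ell(u)}$ times the dual of $[\co_{X^u}]$. If $\sigma$ is small and antidominant, then all $n_j=-1$, and the limit is $(-1)^{\ell(u)}$ times the dual of $\xi^u=[\co_{X^u}(-\partial X^u)]$; compare \cite[\S2]{GK}.

Thus the signed structure constants in the conjectures of Griffeth--Ram and of Graham--Kumar are, after applying $e^\beta\mapsto e^{-\beta}$, two limits of the same positive function. In the limit we recover the nonnegativity of their values at the points where all $e^\beta>1$. This is weaker than the statement about coefficients proved in \cite{AGM}.
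\end{remark}

\begin{remark}\label{r.open}
The constant $C$ produced by the proof is far from optimal. For $G=SL_2$, Example \ref{x.p1} shows that $d\ge2h$ suffices for positivity. It would be interesting to determine the exact region of positivity in general.

The restriction to $G/B$ enters in Proposition \ref{p.monotone}. On $G/P$ the standard sheaf of a cell need not contain those of the smaller cells, and monotonicity fails. For example, three general open cells of $\bp^2$ meet in a torus, whose Euler characteristic is zero, although the closed intersection has nonempty finite strata. An extension of Theorem \ref{t.main} to $G/P$ would therefore require cancellation among the correction terms in \eqref{e.expand}. We have not proved such a cancellation.
\end{remark}

\end{document}
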